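# Weyl's law for the metric entropy of Sobolev and Hölder balls

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kolmogorov–Tikhomirov and Birman–Solomyak proved that the $\varepsilon$-entropy in $L_q$ of the unit ball of $W^r_p(\Omega)$, $\Omega\subset\mathbb R^n$, has order $\varepsilon^{-n/r}$. We prove that it is asymptotically equal to a constant times $\varepsilon^{-n/r}$, for every dimension, every real $r>0$, and all $1\le p,q\le\infty$ for which the embedding is compact. We give Weyl-type formulas for the dependence of the constant on the domain and on a weight. We also obtain exact asymptotics for the entropy numbers of Triebel's singular embedding, and a Weyl law for widths.

## 1. Introduction

For $K\subset L_q$, let $H(K,\varepsilon)$ be the natural logarithm of the least number of closed $\varepsilon$-balls of $L_q$ that cover $K$. Let $\Omega\subset\mathbb R^n$ be a bounded Lipschitz domain, and assume throughout that
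$$r>0,\qquad 1\le p,q\le\infty,\qquad \kappa:=\frac rn-\frac1p+\frac1q>0 .$$
The unit ball $B$ of $W^r_p(\Omega)$ satisfies
$$c\,\varepsilon^{-n/r}\le H(B,\varepsilon)\le C\varepsilon^{-n/r}\qquad(\varepsilon\to0).\tag{1.1}$$
This is due to Kolmogorov and Tikhomirov [KT] for Hölder classes and to Birman and Solomyak [BS] for Sobolev classes. See [ET, §3.3] for the full range.

To my knowledge, convergence of $\varepsilon^{n/r}H(B,\varepsilon)$ was known in two situations.

- For Lipschitz functions on an interval in the uniform norm, it follows from an explicit construction [KT].
- For $p=q=2$ the ball is an ellipsoid, and it follows from spectral asymptotics. See Donoho [Do], Luschgy–Pagès [LP], and Allard–Bölcskei [AB1], who also obtain a second term.

Allard and Bölcskei [AB2] study the leading constants for $\ell_p$-ellipsoids and apply this to Besov balls. However, the passage from functions to sequences changes norms by constant factors, so it does not decide whether the limit exists.

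### Setting

Write $r=m+\alpha$ with $m\in\mathbb N_0$ and $0\le\alpha<1$. Let $m'$ be the largest integer smaller than $r$. Put $\nabla^mf=(D^\beta f)_{|\beta|=m}$, and fix any norm $|\cdot|$ on such vectors. Let $a$ be continuous and positive on $\overline\Omega$. Define
$$[f]_{U,a}=\big\|a\,|\nabla^mf|\big\|_{L_p(U)}\qquad(\alpha=0),$$
$$[f]_{U,a}=\Big\|a(x)\frac{|\nabla^mf(x)-\nabla^mf(y)|}{|x-y|^\alpha}\Big\|_{L_p(U\times U,\ |x-y|^{-n}dx\,dy)}\qquad(\alpha>0).$$
We omit $a$ when $a\equiv1$. The space $W^r_p(U)$ consists of the $f\in W^m_p(U)$ with $[f]_U<\infty$. For $p=\infty$ it is a Hölder space.

A **Sobolev ball** is a bounded subset of $W^r_p(\Omega)$ of the form
$$B=\{f\in X:\|f\|_X\le1\},\qquad \|f\|_X=\Psi\big([f]_{\Omega,a},\|f\|'\big),$$
where

- $X\subset W^r_p(\Omega)$ is a linear subspace containing all compactly supported elements;
- $\|\cdot\|'$ is a continuous seminorm on $W^{m'}_p(\Omega)$;
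- $\Psi$ is a norm on $\mathbb R^2$, monotone on the positive quadrant, with $\Psi(1,0)=1$.

This covers the norms $(\sum_{|\beta|\le m}\|D^\beta f\|_p^p)^{1/p}$ and $\|f\|_p+[f]_\Omega$ and the usual Hölder norms, with or without boundary conditions. We also use the seminorm ball modulo polynomials,
$$\mathcal N(U)=\Big\{f\in W^r_p(U):[f]_U\le1,\ \int_Ux^\beta f=0\text{ for }|\beta|\le m'\Big\}.$$
Scalars are real or complex unless specified.

### Results

**Theorem 1.** There are constants $0<\gamma_D\le\gamma_N<\infty$, depending only on $n,r,p,q$, the norm $|\cdot|$ and the scalar field, with the following properties.

**(a)** For every Sobolev ball $B$, the limit
$$h(B)=\lim_{\varepsilon\to0}\varepsilon^{n/r}H(B,\varepsilon)$$
exists. It satisfies $\gamma_DW\le h(B)\le\gamma_NW$, where $W=\big(\int_\Omega a^{-1/\kappa}\big)^{\kappa n/r}$.

**(b)** If $a\equiv1$ and the compactly supported functions are dense in $X$, then $h(B)=\gamma_D|\Omega|^{\kappa n/r}$. Also $h(\mathcal N(\Omega))=\gamma_N|\Omega|^{\kappa n/r}$.

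**(c)** We have $\gamma_D=\gamma_N$ in each of these cases: $r\notin\mathbb N$; $n=1$; $r=1$ with real scalars; $p=2$ with $|\cdot|$ Euclidean. In these cases, for all boundary conditions and lower-order terms,
$$H(B,\varepsilon)=(\gamma_D+o(1))\Big(\int_\Omega a^{-1/\kappa}\Big)^{\kappa n/r}\varepsilon^{-n/r}.$$

In terms of entropy numbers, (a) says that $k^{r/n}e_k(X\hookrightarrow L_q)\to(h(B)/\ln2)^{r/n}$.

The next result concerns a singular weight. For $p<\infty$, $m\in\mathbb N$ and $\sigma>0$, let $E^m_{p,\sigma}$ be the completion of $C^m_0(\{|x|<1\})$ in the norm
$$\|f\|_\sigma=\Big(\int|x|^{mp}(1+|\ln|x||)^{\sigma p}\sum_{|\beta|=m}|D^\beta f|^p\Big)^{1/p}.$$
Triebel [Tr] for $p=2$, and Mieth [Mi] for all $p$, proved that $e_k(E^m_{p,\sigma}\hookrightarrow L_p)$ has the order of
$$\varphi_k=\begin{cases}k^{-m/n},&\sigma>m/n,\\ (k^{-1}\ln k)^{m/n},&\sigma=m/n,\\ k^{-\sigma},&\sigma<m/n.\end{cases}\tag{1.2}$$

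**Theorem 2.** In all three regimes, $e_k(E^m_{p,\sigma}\hookrightarrow L_p)/\varphi_k$ converges to a finite positive limit.

Finally, let $w_k(\Omega)$ be the Kolmogorov, Gelfand or linear $k$-width in $L_q$ of $\{f\in W^r_p(\Omega):[f]_\Omega\le1\}$. Functionals and operators in these definitions are continuous on $W^r_p$. Put $\omega=r/n-(1/p-1/q)_+$ and $Q_0=(0,1)^n$.

**Theorem 3.** We have $k^\omega w_k(\Omega)\to C_w|\Omega|^\kappa$, where $C_w=\inf_{k\ge1}k^\omega w_k(Q_0)$. For Gelfand widths, the same limit holds for every Sobolev ball with $a\equiv1$.

The constant $C_w$ is positive whenever $k^{-\omega}$ is the true order, in particular for $q\le p$ (see [Pi, ET]).

**What is not proved.** The constants are characterised variationally, not in closed form. I do not know whether $\gamma_D=\gamma_N$ outside the cases in (c). Edmunds and Lang [EL] ask whether $k^{m/n}a_k(\mathring W^m_p\hookrightarrow L_p)$ converges, where $a_k$ are the approximation numbers. Theorem 3 answers the analogous questions for Gelfand numbers and for approximation numbers modulo polynomials, but not that question itself. Section 8 shows that boundary conditions can change the leading constant for widths.

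### Method

We use Dirichlet–Neumann bracketing, as Evans–Harris [EH] and Mieth [Mi] do in $L_p$. Covering numbers are not multiplicative under products, so we replace them by a *soft covering number* that is. Lemma 2.2 converts back with asymptotically no loss.

The soft covering number combines fractional covers and their random rounding [Lo] with the exponential kernel of rate–distortion theory [Be]. Blow-up, gluing and laminates are borrowed from the calculus of variations. Nonlinear Weyl laws with inexplicit constants were obtained by bracketing in [LMN, Ma].

We use the upper bound in (1.1) and standard facts on Sobolev spaces: extension, compact embedding, and the Poincaré and Friedrichs inequalities.

## 2. Soft covering numbers

In this section $s>0$ is arbitrary, $1/u=1/s+1/q$, and $\kappa=1/u-1/p>0$. Later $s=n/r$ unless stated otherwise.

Sets are nonempty totally bounded subsets of $L_q$-spaces. A product of sets lies in $L_q$ of the disjoint union of the measure spaces. We write $\cong$ for congruence under an isometry of the ambient spaces.

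Put $\Gamma(z)=\exp(-\|z\|_q^q)$ if $q<\infty$, and $\Gamma(z)=\mathbf 1_{\{\|z\|_\infty\le1\}}$ if $q=\infty$. A *soft cover* of $K$ is a finitely supported positive measure $\nu$ on $L_q$ such that
$$\int\Gamma(x-y)\,d\nu(y)\ge1\qquad\text{for all }x\in K.$$
Let $e^{F(K)}$ be the infimum of the masses of soft covers. Then $F$ is nonnegative, finite, monotone and translation invariant. Also $F(\lambda K)$ is nondecreasing in $\lambda>0$, since $\Gamma(tz)\ge\Gamma(z)$ for $0<t\le1$.

The key property is
$$F(K_1\times K_2)=F(K_1)+F(K_2).\tag{2.1}$$
Product measures give "$\le$". Conversely, let $\nu$ be a soft cover of the product. For each $x_2\in K_2$, the first marginal of $\Gamma(x_2-y_2)\,d\nu(y_1,y_2)$ is a soft cover of $K_1$, so it has mass at least $e^{F(K_1)}$. Hence $e^{-F(K_1)}$ times the second marginal of $\nu$ is a soft cover of $K_2$. This proves (2.1). In particular, extension by zero does not change $F$.

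For $q<\infty$, put $\theta=u/q\in(0,1)$ and
$$\Phi(c)=\sup_{t>0}(ct^\theta-t)=\Phi(1)\,c^{s/u}.$$
For $q=\infty$, put $\Phi(c)=c$. Define
$$c_*(K)=\liminf_{\lambda\to\infty}\frac{F(\lambda K)}{\lambda^u},\qquad \bar c(K)=\limsup_{\lambda\to\infty}\frac{F(\lambda K)}{\lambda^u},\qquad c^*(K)=\Phi^{-1}\Big(\limsup_{\varepsilon\to0}\varepsilon^sH(K,\varepsilon)\Big).$$

Placing equal masses at the centres of a cover gives
$$F(\lambda K)\le H(K,\varepsilon)+(\lambda\varepsilon)^q\qquad(q<\infty),\tag{2.2}$$
and $F(K/\varepsilon)\le H(K,\varepsilon)$ for $q=\infty$. In (2.2) take $\lambda^q=t\varepsilon^{-q-s}$, so that $\lambda^u=t^\theta\varepsilon^{-s}$, and optimise in $t$. For all $q$ we obtain
$$c_*\le\bar c\le c^*,\qquad \liminf_{\varepsilon\to0}\varepsilon^sH(K,\varepsilon)\ge\Phi(c_*(K)).$$
Call $K$ **regular** if $c^*(K)=c_*(K)<\infty$. For a regular set, $\varepsilon^sH(K,\varepsilon)\to\Phi(c_*(K))$.

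All three quantities are monotone, translation invariant and homogeneous of degree $u$. The value of $c^*$ on a finite union is the maximum of its values on the members. Restricting functions to a subset does not increase $c^*$. Adding a bounded finite-dimensional set does not change it. Moreover,
$$c_*\Big(\prod K_i\Big)\ge\sum c_*(K_i),\qquad c^*\Big(\prod K_i\Big)\le\sum c^*(K_i).\tag{2.3}$$
The first inequality follows from (2.1). For the second, take $c_i>c^*(K_i)$ and $c=\sum c_i$, and cover $K_i$ with radius $(c_i/c)^{1/q}\varepsilon$. Then use $\sum\Phi(c_i)(c_i/c)^{-s/q}=\Phi(c)$.

**Lemma 2.1.** Suppose that for every $N=M^n$, $M\in\mathbb N$, the set $K$ contains a congruent copy of $(N^{-1/u}K)^N$. Then
$$c_*(K)=\bar c(K)=\sup_{\lambda>0}\lambda^{-u}F(\lambda K).$$
This number is positive if $K$ has at least two points.

*Proof.* Fix $\lambda_0$ and let $M=\lfloor(\lambda/\lambda_0)^{u/n}\rfloor$. By (2.1), $F(\lambda K)\ge M^nF(\lambda_0K)$. Thus $c_*(K)\ge\lambda_0^{-u}F(\lambda_0K)$.

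If $x\ne x'$ lie in $K$ and $\lambda$ is large, then $\Gamma(\lambda x-y)+\Gamma(\lambda x'-y)\le3/2$ for all $y$. Hence $F(\lambda K)\ge\ln(4/3)$. ∎

**Lemma 2.2 (from soft covers to covers).** If $c^*(K_i)<\infty$ for $1\le i\le N$, then
$$c^*\Big(\prod K_i\Big)\le\sum_i\bar c(K_i)+\max_i\bar c(K_i).$$

*Proof.* Let $K=\prod K_i$ and $L=\varepsilon^{-s}$.

*Step 1: rounding.* Suppose that for every small $\varepsilon$ there is a probability measure $\mu$ with
$$\mu\{y:\|x-y\|_q\le\varepsilon\}\ge e^{-hL}\qquad(x\in K).\tag{2.4}$$
By (2.3), $K$ has an $\eta\varepsilon$-net $Z\subset K$ with $\ln|Z|=O_\eta(L)$. Sample $\lceil e^{hL}(1+\ln|Z|)\rceil$ independent points from $\mu$. By the union bound, with positive probability every point of $Z$ is within $\varepsilon$ of a sample. Thus $H(K,(1+\eta)\varepsilon)\le hL+O_\eta(\ln L)$, and so $\Phi(c^*(K))\le h$.

For $q=\infty$, normalised soft covers give (2.4) for any $h>\sum\bar c(K_i)$, and we are done. Assume now that $q<\infty$.

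*Step 2: one measure for each factor.* Fix $c_i>c_i'>\bar c(K_i)$ and $\eta>0$, and put $c=\sum c_i$. Choose $t_j=(1+\eta)^jt_0$, $0\le j\le J$, with
$$ct_0^\theta\le\Phi(c),\qquad ct_J^{\theta-1}\le1.$$
Take nearly optimal soft covers of $\lambda_jK_i$, where $\lambda_j^q=t_j\varepsilon^{-q-s}$. Rescale them, normalise them, and average over $j$. For small $\varepsilon$ this gives probability measures $\mu_i$ with
$$\int e^{-\lambda_j^q\|x_i-y\|_q^q}\,d\mu_i(y)\ge\frac{e^{-c_i't_j^\theta L}}{J+1}\qquad(x_i\in K_i,\ 0\le j\le J).$$

If a random variable $Y\ge0$ satisfies $\mathbb P(Y\le z)\le e^{z-b}$ for all $z\ge0$, where $b\ge0$, then
$$\mathbb Ee^{-Y}=\int_0^\infty e^{-z}\,\mathbb P(Y\le z)\,dz\le(1+b)e^{-b}.$$
Apply this with $Y=\lambda_j^q\|x_i-y\|_q^q$ and $b=c_it_j^\theta L$. It follows that, once $\varepsilon$ is small enough, every $x\in K$ admits numbers $d_{ij}\ge0$ with
$$\mu_i\{y:\|x_i-y\|_q^q\le d_{ij}\varepsilon^q\}\ge\exp\big(-L(c_it_j^\theta-t_jd_{ij})\big).$$
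Since $\mu_i$ is a probability measure, $t_jd_{ij}\le c_it_j^\theta$.

*Step 3: choosing the indices.* Fix $x$. Call $(j_1,\dots,j_N)$ *feasible* if $\sum_id_{ij_i}\le1$. For a feasible vector, $\mu=\bigotimes\mu_i$ gives the $\varepsilon$-ball around $x$ mass at least $e^{-SL}$, where
$$S=\sum_i\big(c_it_{j_i}^\theta-t_{j_i}d_{ij_i}\big).$$
The vector $(J,\dots,J)$ is feasible. Lower its entries by one, in cyclic order, for as long as feasibility is preserved.

If we reach $(0,\dots,0)$, then $S\le ct_0^\theta\le\Phi(c)$. Otherwise we stop with all entries in some $\{j,j+1\}$, and lowering an entry $i_0$ to $j$ would violate feasibility. Then $\sum_id_{ij_i}>1-d_{i_0j}$, so
$$S\le(1+\eta)ct_j^\theta-t_j+c_{i_0}t_j^\theta\le\Phi\big((1+\eta)c+\max c_i\big).$$
The measure $\mu$ does not depend on $x$, so (2.4) holds with this last value of $h$. Let $\eta\to0$ and $c_i\downarrow\bar c(K_i)$. ∎

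For absolutely convex sets, define
$$\bigoplus K_i=\bigcup_{\rho_i\ge0,\ \|\rho\|_{\ell_p}\le1}\ \prod\rho_iK_i .$$
A finite sum of this kind is covered by finitely many products with $\|\rho\|_{\ell_p}\le1+\eta$. Since $u/p+u\kappa=1$, Hölder's inequality gives $\max_{\|\rho\|_{\ell_p}\le1}\sum\rho_i^uV_i^{u\kappa}=(\sum V_i)^{u\kappa}$ for $V_i>0$.

Let $c^*(K)<\infty$, $K'=\bigoplus V_i^\kappa K$ and $V=\sum V_i$. Then (2.3) and Lemma 2.2 give
$$V^{u\kappa}c_*(K)\le c_*(K')\le c^*(K')\le V^{u\kappa}c^*(K),\tag{2.5}$$
$$c^*(K')\le\big(V^{u\kappa}+\max V_i^{u\kappa}\big)\,\bar c(K).\tag{2.6}$$

## 3. Bracketing

Cubes are open and parallel to the axes.

**Neumann cells.** Scaling gives $\mathcal N(\ell U)\cong\ell^{n\kappa}\mathcal N(U)$. Put $c_N=c^*(\mathcal N(Q_0))$, which is finite by (1.1). For disjoint Lipschitz domains $U_i\subset U$,
$$\big\|([f]_{U_i})_i\big\|_{\ell_p}\le[f]_U.\tag{3.1}$$
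Consider a bounded set in $W^r_p(U)$ on which $[f]_U\le1$. By (3.1), its restriction to $\bigcup U_i$ lies in $\bigoplus\mathcal N(U_i)$ plus a bounded set of piecewise polynomials.

**Lemma 3.1.** Let $B$ be bounded in $W^r_p(\Omega)$.

(i) For measurable $E\subset\Omega$, we have $c^*(B|_E)\le C|\overline E|^{u\kappa}$, with $C$ independent of $E$.

(ii) There is $g$ in the $W^{m'}_p$-closure of $B$ such that $c^*(B\cap\mathcal U)=c^*(B)$ for every $W_p^{m'}$-neighbourhood $\mathcal U$ of $g$.

*Proof.* (i) Extend the functions boundedly to $\mathbb R^n$. Cover $\overline E$, up to a null set, by finitely many disjoint cubes of total volume at most $|\overline E|+\eta$. Apply (3.1) and (2.5).

(ii) The closure is compact. If no such $g$ existed, $B$ would be a finite union of sets with strictly smaller $c^*$. ∎

**Dirichlet cells.** Let $v$ be compactly supported in a cube $Q$. If $r\in\mathbb N$, put $[v]_Q^*=[v]_Q$. Otherwise let $\Lambda=2\max a/\min a$, and let $[v]^*_Q$ be the $\ell_p$-norm of the pair
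$$[v]_Q,\qquad\Lambda\Big\|\frac{|\nabla^mv(x)|}{|x-y|^\alpha}\Big\|_{L_p(Q\times Q^c,\ |x-y|^{-n}dx\,dy)}.$$
Let $\mathcal D(Q)$ be the set of such $v$ with $[v]_Q^*\le1$. Then $\mathcal D(Q)\cong|Q|^\kappa\mathcal D(Q_0)$. If $Q$ has side $\ell\le1$, then
$$\|v\|_{W^{m'}_p(Q)}\le C\ell^{\,r-m'}[v]^*_Q.\tag{3.2}$$

Suppose the $v_i$ are compactly supported in disjoint cubes $Q_i$, contained in $Q$ or in $\Omega$ respectively. Then
$$\Big[\sum v_i\Big]^*_Q\le\big\|([v_i]^*_{Q_i})_i\big\|_{\ell_p},\qquad\Big[\sum v_i\Big]_{\Omega,a}\le\Big\|\big(\sup_{Q_i}a\cdot[v_i]^*_{Q_i}\big)_i\Big\|_{\ell_p}.\tag{3.3}$$
This is clear for integer $r$. For fractional $r$, let $v=\sum v_i$ and consider the pairs $(x,y)$ that do not lie in a common $Q_i$. On these pairs use $|\nabla^mv(x)-\nabla^mv(y)|\le|\nabla^mv(x)|+|\nabla^mv(y)|$ and symmetry. The resulting factor $2$ and the variation of $a$ are absorbed by $\Lambda$.

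By (3.3), $\mathcal D(Q_0)$ satisfies the hypothesis of Lemma 2.1. Hence
$$c_D:=c_*(\mathcal D(Q_0))=\bar c(\mathcal D(Q_0))=\sup_\lambda\lambda^{-u}F(\lambda\mathcal D(Q_0))>0.$$
We set $\gamma_D=\Phi(c_D)$ and $\gamma_N=\Phi(c_N)$. Section 5 shows that $c_D$ does not depend on $\Lambda$.

**Proposition 3.2.** Let $B$ be a Sobolev ball and $I=(\int_\Omega a^{-1/\kappa})^{u\kappa}$. Then
$$c_DI\le c_*(B)\le c^*(B)\le c_NI .$$

*Proof.* Let $Q_i$ be the cubes of a grid of mesh $\delta$ that lie in $\Omega$, with centres $x_i$. By (3.2) and (3.3),
$$\bigoplus a(x_i)^{-1}\mathcal D(Q_i)\subset(1+o(1))B\qquad(\delta\to0).$$
The restriction of $B$ to $\bigcup Q_i$ lies in $(1+o(1))\bigoplus a(x_i)^{-1}\mathcal N(Q_i)$ plus a bounded finite-dimensional set. Apply (2.5) with $V_i=a(x_i)^{-1/\kappa}|Q_i|$. The rest of $\Omega$ contributes $o(1)$, by (2.3) and Lemma 3.1(i). ∎

## 4. Integer smoothness

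Let $r=m\in\mathbb N$. On a small cube, $\nabla^mf$ may have a nonzero mean, and subtracting the mean can increase its $L_p$-norm. We therefore keep the mean as a parameter. For a constant vector $A$, put
$$K(Q,A,\rho)=\{v\in W^m_p\text{ compactly supported in }Q:\ \|A+\nabla^mv\|_{L_p(Q)}\le\rho\}.$$
We consider only nonempty sets of this form. Jensen's inequality then gives $|A||Q|^{1/p}\le\rho$, so
$$K(Q,A,\rho)\subset2\rho\,\mathcal D(Q).\tag{4.1}$$
The rescaling $v\mapsto\ell^mv(\cdot/\ell)$ gives
$$K(Q,A,\rho|Q|^{1/p})\cong|Q|^{1/u}K(Q_0,A,\rho).\tag{4.2}$$
Subdividing $Q$ into $M^n$ cubes shows that Lemma 2.1 applies. Thus $c_*=\bar c$ for each of these sets.

**Proposition 4.1.** Every Sobolev ball $B$ of integer order is regular. This also holds if $\Omega$ has finitely many components with disjoint closures.

*Proof.* We construct a product of sets $K(Q,A,\rho)$ that carries almost all the entropy of $B$ and has a translate inside $(1+o(1))B$. Here $o(1)$ refers to letting first $\delta\to0$ and then $\eta\to0$.

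*Step 1: cubes.* Take $g$ from Lemma 3.1(ii). Then $\nabla^{m-1}g$ lies in $W^1_p$ if $p>1$, and in $BV$ if $p=1$. Such functions are differentiable in the $L_p$ sense almost everywhere [EG, §§6.1–6.2].

Hence, for almost every $x$ and every sufficiently small cube $Q$ centred at $x$, of side $\ell$, there is a polynomial $P$ of degree at most $m$ with
$$\sum_{j<m}\ell^{\,j-m}\|\nabla^j(g-P)\|_{L_p(Q)}<\delta|Q|^{1/p}.\tag{4.3}$$
Indeed, differentiability controls the term $j=m-1$. Choose the lower coefficients of $P$ so that the lower derivatives of $g-P$ have mean zero, and apply Poincaré's inequality.

By Vitali's theorem there are finitely many disjoint such cubes $Q_i\Subset\Omega$, of side less than $\delta$, that cover all but measure $\eta$ of $\Omega$. Let $x_i$ be their centres and $P_i$ their polynomials, and put $A_i=\nabla^mP_i$. The functions that satisfy all these inequalities (4.3) in place of $g$ form a neighbourhood $\mathcal U$ of $g$.

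Choose concentric cubes $Q_i''\Subset Q_i'\Subset Q_i$ with $|Q_i''|=(1-\eta)|Q_i|$. Choose cutoffs with values in $[0,1]$ such that
$$\chi_i\in C_c^\infty(Q_i'),\quad\chi_i=1\text{ on }Q_i'',\qquad\psi_i\in C^\infty_c(Q_i),\quad\psi_i=1\text{ on }Q_i'.$$
Take them all to be rescalings of one configuration depending only on $\eta$. For $f\in B\cap\mathcal U$ and $\phi\in\{\chi_i,\psi_i\}$, Leibniz's rule gives
$$\big\|\nabla^m(\phi(f-P_i))-\phi(\nabla^mf-A_i)\big\|_{L_p(Q_i)}\le C_\eta\delta|Q_i|^{1/p}.\tag{4.4}$$

*Step 2: the product.* For $f\in B\cap\mathcal U$, put
$$v_i(f)=\chi_i(f-P_i),\qquad\rho_i(f)=\|A_i+\nabla^mv_i(f)\|_{L_p(Q_i')}.$$
The numbers $\rho_i(f)$ are bounded. Split $B\cap\mathcal U$ into finitely many classes on which each $\rho_i(f)$ varies by at most $\delta|Q_i|^{1/p}$. Some class $B'$ has $c^*(B')=c^*(B)$. Fix $f_0\in B'$ and define
$$\rho_i=\rho_i(f_0)+\delta|Q_i|^{1/p},\qquad K_i=K(Q_i',A_i,\rho_i).$$
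For $f\in B'$ we have $v_i(f)\in K_i$, and $f=P_i+v_i(f)$ on $Q_i''$. The complement of $\bigcup Q_i''$ in $\overline\Omega$ has measure $O(\eta)$. So (2.3) and Lemmas 2.2 and 3.1(i) give
$$c^*(B)\le\sum_ic_*(K_i)+\max_ic_*(K_i)+o(1).\tag{4.5}$$

*Step 3: gluing.* Integrate the expression in (4.4) with $\phi=\chi_i$ and $f=f_0$. Since $\int\nabla^mv_i(f_0)=0$, we get
$$(1-\eta)|A_i||Q_i|^{1/p}\le\|\nabla^mf_0\|_{L_p(Q_i)}+C_\eta\delta|Q_i|^{1/p}.\tag{4.6}$$
Put
$$G=f_0+\sum\psi_i(P_i-f_0)\in X,\qquad f_1=G+\sum v_i(f_0).$$
Let $\phi_i=\psi_i-\chi_i$, which takes values in $[0,1]$. Outside the cubes, $f_1=f_0$. On $Q_i$, by (4.4),
$$\nabla^mf_1=(1-\phi_i)\nabla^mf_0+\phi_iA_i$$
up to an error of $L_p$-norm at most $2C_\eta\delta|Q_i|^{1/p}$.

If $p<\infty$, then $\phi_i$ is supported on a fraction at most $\eta$ of $Q_i$, so (4.6) gives $\|\sum\phi_iA_i\|_p=o(1)$. If $p=\infty$, then (4.6) bounds the convex combination by $\|\nabla^mf_0\|_{L_\infty(Q_i)}+o(1)$. Since $a$ is uniformly continuous and bounded below, in both cases
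$$[f_1]_{\Omega,a}\le[f_0]_{\Omega,a}+o(1).$$
On $Q_i'$ we have $G=P_i$, so $\|\nabla^mf_1\|_{L_p(Q_i')}=\rho_i(f_0)$. It follows that
$$\|(a(x_i)\rho_i)_i\|_{\ell_p}\le1+o(1).\tag{4.7}$$
In particular, (4.1) gives $\max_ic_*(K_i)\le C\delta^{nu\kappa}=o(1)$.

Now let $f=G+\sum v_i$ with arbitrary $v_i\in K_i$. Then $f=f_1$ outside $\bigcup Q_i'$, and
$$\|\nabla^mf\|_{L_p(Q_i')}\le\|\nabla^mf_1\|_{L_p(Q_i')}+\delta|Q_i|^{1/p}.$$
Hence $[f]_{\Omega,a}\le[f_0]_{\Omega,a}+o(1)$, uniformly in the $v_i$.

Also, $f-f_0$ is a sum of functions compactly supported in disjoint cubes of side less than $\delta$. By (3.2), $\|f-f_0\|_{W^{m-1}_p}=o(1)$. Therefore $\|f\|_X\le1+o(1)$, that is,
$$G+\prod K_i\subset(1+o(1))B .$$
By (2.3), $\sum c_*(K_i)\le c_*(B)+o(1)$. Together with (4.5), this gives $c^*(B)\le c_*(B)$. ∎

## 5. Fractional smoothness

**Proposition 5.1.** If $r\notin\mathbb N$, then $c_N=c_D$.

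*Proof.* By Proposition 3.2 it suffices to show $c_N\le c_D$. Let $B=\mathcal N(Q_0)$, and take $g$ from Lemma 3.1(ii). Here $m'=m$, and $[g]_{Q_0}\le1$ by lower semicontinuity.

*Claim.* For all $\eta,\delta>0$ there are $g'\in W^r_p(Q_0)$ and a neighbourhood $\mathcal U$ of $g$ such that
$$[f-g']_{Q_0}\le1+\eta,\qquad\|f-g'\|_{W^m_p}\le\delta\qquad(f\in B\cap\mathcal U).$$

Write $\Delta f(x,y)=(\nabla^mf(x)-\nabla^mf(y))/|x-y|^\alpha$. On $\{|x-y|\ge t\}$, the $L_p$-norm of $\Delta f$ is at most $C_t\|f\|_{W^m_p}$.

If $p<\infty$, take $g'=g$. Choose $t$ so that $\Delta g$ has norm at most $\eta/2$ on $\{|x-y|<t\}$. Then
$$[f-g]_{Q_0}\le1+\eta/2+C_t\|f-g\|_{W^m_p},$$
which proves the claim.

If $p=\infty$, we average over separated scales, a device familiar from the theory of M-ideals. By extension and mollification, $g$ is a $W^m_\infty$-limit of smooth functions with seminorm at most $C$. Fix $J$ and put $t_0=\sqrt n$. Choose inductively such functions $g_j$ and numbers $0<t_j<t_{j-1}$, for $1\le j\le J$, so that $\|g_j-g\|_{W^m_\infty}<\delta/2$ and
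$$|\Delta(g_j-g)|\le1/J\ \text{ if }|x-y|\ge t_{j-1},\qquad|\Delta g_j|\le1/J\ \text{ if }|x-y|\le t_j.$$
Let $g'=J^{-1}\sum g_j$. At any pair $(x,y)$, one of these two bounds applies for all but at most one $j$. Thus
$$\Delta g'=b\,\Delta g+O(1/J),$$
where $b=b(x,y)\in[0,1]$, and $b=0$ for $|x-y|\le t_J$. For $f\in B$ close enough to $g$, we have $|\Delta(f-g)|\le1/J$ when $|x-y|\ge t_J$. Hence $\Delta(f-g')=(1-b)\Delta f+O(1/J)$ everywhere. Taking $J$ large proves the claim.

Now divide $Q_0$ into $N=M^n$ equal cubes $Q_i$. Take $\chi_i\in C^\infty_c(Q_i)$ with values in $[0,1]$, equal to $1$ on a cube $Q_i''$ of volume $(1-\eta)|Q_i|$. Leibniz's rule gives
$$[\chi_iw]^*_{Q_i}\le[w]_{Q_i}+C_{N,\eta}\|w\|_{W^m_p(Q_i)}.$$
Indeed, the main term of $\Delta(\chi_iw)$ is $\chi_i(x)\Delta w(x,y)$. The other terms are bounded by $C\|w\|_{W^m_p}$ because $\alpha<1$. So is the exterior term, because $\operatorname{supp}\chi_i\Subset Q_i$.

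Apply the claim with $\delta$ small, and use (3.1). On $\bigcup Q_i''$, the set $(B\cap\mathcal U)-g'$ lies in the restriction of $(1+2\eta)\bigoplus\mathcal D(Q_i)$. By (2.6) and Lemma 3.1,
$$c_N\le(1+2\eta)^u(1+N^{-u\kappa})\,c_D+C\eta^{u\kappa}.$$
Let $N\to\infty$ and $\eta\to0$. ∎

## 6. Proof of Theorem 1

Propositions 3.2, 4.1 and 5.1 show that every Sobolev ball is regular. They give (a), and the case $r\notin\mathbb N$ of (c).

For large $R$, the Sobolev ball
$$B_R(\Omega)=\{f:[f]_\Omega\le1,\ \|f\|_p\le R\}$$
contains $\mathcal N(\Omega)$. It is contained in $\mathcal N(\Omega)$ plus a bounded set of polynomials. So $h(\mathcal N(\Omega))$ exists and equals $h(B_R(\Omega))$. This completes the fractional case. Assume now that $r=m\in\mathbb N$.

**Part (b).** By Vitali's theorem, $Q_0$ contains finitely many disjoint homothetic copies $\Omega_i$ of $\Omega$ with total volume at least $1-\eta$.

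Define $\mathcal D(\Omega)$ as for cubes. It is a Sobolev ball, and $\bigoplus\mathcal D(\Omega_i)\subset\mathcal D(Q_0)$. By (2.5),
$$c_D\ge\big((1-\eta)/|\Omega|\big)^{u\kappa}c_*(\mathcal D(\Omega)).$$
The ball $B$ in (b) lies in the closure of $\mathcal D(\Omega)$, so $h(B)\le\gamma_D|\Omega|^{s\kappa}$.

Similarly, (3.1), (2.5) and Lemma 3.1(i) give
$$c_N\le|\Omega|^{-u\kappa}c^*(\mathcal N(\Omega))+C\eta^{u\kappa}.$$
So $h(\mathcal N(\Omega))\ge\gamma_N|\Omega|^{s\kappa}$. The opposite inequalities are contained in (a).

**Part (c).** We claim that, in the remaining cases listed, $K=K(Q_0,A,\rho)$ satisfies
$$c_*(K)\le\rho^uc_D.\tag{6.1}$$
If $p=2$ and the norm is Euclidean, then $A$ is orthogonal to $\nabla^mv$ in $L_2$. Hence $K\subset\rho\mathcal D(Q_0)$, which gives (6.1).

If $n=1$, or if $m=1$ with real scalars, then $A=b\,(e^\beta)_{|\beta|=m}$ for a scalar $b$ and a unit vector $e\in\mathbb R^n$. Let $\zeta$ be periodic with $\zeta^{(m)}(t)=\operatorname{sgn}\sin t$. Let $\chi\in C_c^\infty(Q_0)$ take values in $[0,1]$ and equal $1$ on a cube of volume $1-\eta$. Put
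$$G(x)=\chi(x)\,b\,\delta^m\zeta(e\cdot x/\delta).$$
Then $|\nabla^mG|\le|A|+C\delta\le\rho+C\delta$, with $C$ independent of $\delta$. There are finitely many disjoint cubes $Q_i$, of total volume at least $1-2\eta$, on each of which $\nabla^mG$ is constantly $A$ or constantly $-A$. With the corresponding signs,
$$G+\prod\pm K(Q_i,A,\rho|Q_i|^{1/p})\subset(\rho+C\delta)\mathcal D(Q_0).$$
By (4.2) and (2.3), $(1-2\eta)c_*(K)\le(\rho+C\delta)^uc_D$. This proves (6.1).

Finally, apply (4.5) and (4.7) to $B_R(Q_0)$. By (6.1), scaling and Hölder's inequality,
$$c_N\le c_D\sum\rho_i^u|Q_i|^{u\kappa}+o(1)\le c_D+o(1).\qquad∎$$

## 7. Proof of Theorem 2

Here $q=p<\infty$. Let $\mathcal B$ be the unit ball of $E^m_{p,\sigma}$. Taking closures changes neither $H$ nor $F$, so we may work with $f\in C^m_0$. Put $\tau=-\ln|x|$.

We use (1.2) and the Hardy inequalities
$$\big\||x|^j(1+\tau)^\sigma\nabla^jf\big\|_p\le C\|f\|_\sigma\qquad(0\le j\le m).$$
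These are [Mi, Proposition 2.2], after a dilation. Suppose a cutoff $\chi(\tau)\in[0,1]$ has derivatives of orders $1,\dots,m$ bounded by $C/R$. Then Leibniz's rule gives
$$\|\chi f\|_\sigma\le(1+C/R)\|f\|_\sigma.\tag{7.1}$$
By (1.2), it suffices to show that the suitably normalised entropy of $\mathcal B$ converges.

**The case $\sigma>m/n$.** Take $s=n/m$. The members of $\mathcal B$ that are compactly supported in $\{0<\tau<3R\}$ form a regular set, by Proposition 4.1. Hence (7.1) gives
$$c^*(\mathcal B|_{\{\tau<R\}})\le(1+C/R)^uc_*(\mathcal B).$$
Fix $\sigma'\in(m/n,\sigma)$. Multiply $f\in\mathcal B$ by a cutoff that vanishes for $\tau\le R/2$ and equals $1$ for $\tau\ge R$. The product has $\|\cdot\|_{\sigma'}$-norm at most $CR^{\sigma'-\sigma}$. By (1.2) for $\sigma'$, we get $c^*(\mathcal B|_{\{\tau\ge R\}})\to0$ as $R\to\infty$. So $\mathcal B$ is regular.

**Reduction for $\sigma\le m/n$.** Let $L(\varepsilon)=\varepsilon^{-1/\sigma}$ if $\sigma<m/n$, and $L(\varepsilon)=\varepsilon^{-1/\sigma}\ln(1/\varepsilon)$ if $\sigma=m/n$.

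Let $K_T$ consist of the $f$ compactly supported in $\{0<\tau<T\}$ with $\||x|^m\nabla^mf\|_p\le1$. By dilation, every $\tau$-interval of length $T$ gives a congruent set. Define
$$\mathcal S_T=\bigoplus_{j\ge1}j^{-\sigma}K_T.$$
Placing the $j$th summand on $((j-1)T,jT)$ gives
$$T^{-\sigma}\mathcal S_T\subset(1+1/T)^\sigma\mathcal B.\tag{7.2}$$

For a converse, let $T=R^2$ with $R\ge3$ an integer. Cover the $\tau$-axis by three sets.

1. The union of the intervals $(jT+R,(j+1)T-R)$, $j\ge1$. By (7.1), the restriction of $\mathcal B$ to this set lies in a restriction of $(1+C/R)T^{-\sigma}\mathcal S_T$.
2. The union of the intervals $[jT-R,jT+R]$, $j\ge1$. Divide it into unit intervals. The $k$th of these starts at a point $\tau\ge kR/4$. Use cutoffs on the tripled intervals, which have bounded overlap, and the Hardy inequalities. The restriction of $\mathcal B$ then lies in a restriction of $CR^{-\sigma}\mathcal S_3$.
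3. The interval $(0,T)$. There the entropy is $O(\varepsilon^{-n/m})=o(L(\varepsilon))$.

Suppose that $H(\mathcal S_T,\varepsilon)/L(\varepsilon)$ converges for each $T$. Cover the three restrictions with radii $(1-2\eta)\varepsilon$, $\eta\varepsilon$ and $\eta\varepsilon$. With (7.2), this gives
$$\limsup\frac{H(\mathcal B,\varepsilon)}{L(\varepsilon)}\le\Big(\frac{1+C/R}{1-2\eta}\Big)^{1/\sigma}\liminf\frac{H(\mathcal B,\varepsilon)}{L(\varepsilon)}+\frac{C\eta^{-1/\sigma}}R .$$
Letting $R\to\infty$ and then $\eta\to0$ proves the theorem. It remains to prove convergence for $\mathcal S=\mathcal S_T$. Write $K=K_T$.

**The case $\sigma<m/n$.** Use Section 2 with $s=1/\sigma$, so that $\kappa=\sigma$. Then $c^*(K)=0$, and $c^*(\mathcal S)<\infty$ by (7.2) and (1.2). Sorting the indices $j$ by their residues modulo $N$ gives, up to congruence,
$$\bigoplus_{i=1}^NN^{-\sigma}\mathcal S\ \subset\ \mathcal S\ \subset\ K^{N-1}\times\bigoplus_{i=1}^NN^{-\sigma}\mathcal S .$$
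The first inclusion and Lemma 2.1 give $c_*(\mathcal S)=\bar c(\mathcal S)$. The second inclusion and (2.6) give $c^*(\mathcal S)\le(1+N^{-u\sigma})\bar c(\mathcal S)$ for every $N$. So $\mathcal S$ is regular.

**The case $\sigma=m/n$.** Take $s=n/m$. By Proposition 4.1, $K$ is regular. Put $c=c_*(K)$.

For the lower bound, let $J=\lfloor\varepsilon^{-s}/\ln(1/\varepsilon)\rfloor$ and $Z=\sum_{j\le J}1/j=(s+o(1))\ln(1/\varepsilon)$. Then
$$\mathcal S\supset\prod_{j\le J}Z^{-1/p}j^{-1/u}K.$$
Fix $t>0$ and take $\lambda^p=tZ\varepsilon^{-p-s}$. The numbers $(\lambda Z^{-1/p}j^{-1/u})^u=t^\theta\varepsilon^{-s}/j$ tend to infinity uniformly in $j\le J$. So (2.1) and (2.2) give
$$H(\mathcal S,\varepsilon)\ge Z\varepsilon^{-s}(ct^\theta-t-o(1)).$$
Hence $\liminf H(\mathcal S,\varepsilon)/L(\varepsilon)\ge s\Phi(c)$.

For the upper bound, choose $J=\lceil C\varepsilon^{-s}\rceil$ so that $j^{-\sigma}K$ lies in the $\varepsilon$-ball around $0$ for $j>J$. Consider an element of $\prod\rho_jj^{-\sigma}K$ with $\|\rho\|_{\ell_p}\le1$. For $j\le J$, round $\rho_j^p$ up to a positive multiple $\tilde\rho_j^{\,p}$ of $\eta/J$. There are at most $2^{(1+1/\eta)J}$ possible outcomes.

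Cover $\tilde\rho_jj^{-\sigma}K$ with radius $\tilde\rho_j\varepsilon$, and replace the components with $j>J$ by zero. Since $H(K,\delta)\le(\Phi(c)+\eta)\delta^{-s}+C_\eta$ for all $\delta>0$, we get
$$H(\mathcal S,(1+\eta)\varepsilon)\le\sum_{j\le J}H(K,j^\sigma\varepsilon)+O_\eta(J)\le(\Phi(c)+\eta)\,\varepsilon^{-s}\ln J+O_\eta(\varepsilon^{-s}).$$
Therefore $H(\mathcal S,\varepsilon)/L(\varepsilon)\to s\Phi(c)$. ∎

## 8. Widths

*Proof of Theorem 3.* We use the Neumann half of the Evans–Harris bracketing. Let $1/t=(1/q-1/p)_+$, so that $\kappa=\omega+1/t$.

On disjoint pieces $U_i$, take direct sums of the approximating subspaces, functionals or operators, with dimensions $k_i$. By (3.1) and Hölder's inequality, the error on $\bigcup U_i$ is at most $\|(w_{k_i}(U_i))_i\|_{\ell_t}$, up to an arbitrarily small amount. Scaling then gives
$$w_{M^nk}(Q_0)\le M^{-n\omega}w_k(Q_0).$$
Since $w_k$ is nonincreasing in $k$, this proves the theorem for cubes.

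Now take disjoint cubes of total volume $V$, and assign dimension $\lceil\nu|Q_i|\rceil$ to $Q_i$. As $\nu\to\infty$, the total dimension is $\nu V+O(1)$ and the error is at most $(C_w+o(1))V^{1/t}\nu^{-\omega}$.

A leftover set $E$ with $|\overline E|<\eta$ is negligible. Subtract a polynomial, extend linearly, cover $E$ by cubes, and use density $\nu\eta^{-1/2}$ in place of $\nu$. This requires dimension at most $\eta^{1/2}\nu+O(1)$ and gives error at most $C\eta^{\omega/2}\nu^{-\omega}$. Filling $\Omega$ with cubes therefore yields
$$\limsup k^\omega w_k(\Omega)\le C_w|\Omega|^\kappa.$$

For the lower bound we may assume $C_w>0$. Suppose $w_k(\Omega)\le C_wV^\kappa k^{-\omega}$ for infinitely many $k$, where $0<V<|\Omega|$. With $\nu=k/V$, the domain $\Omega$ then obeys the same dimension and error bounds as a cube of volume $V$. Take a cube $Q\supset\overline\Omega$, and fill $Q\setminus\Omega$ with cubes as above. We obtain
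$$C_w|Q|^\kappa\le C_w(|Q|-|\Omega|+V)^\kappa,$$
a contradiction.

Finally, let $B$ be a Sobolev ball with $a\equiv1$. Its Gelfand widths are at most $w_k(\Omega)$. For the converse, take $\chi\in C_c^\infty(\Omega)$ with values in $[0,1]$, equal to $1$ outside a set $E$ with $|\overline E|<\eta$. Then
$$\|\chi f\|_X\le[f]_\Omega+C_\chi\|f\|_{W^{m'}_p}.$$
By compactness, the right side is at most $(1+\eta)[f]_\Omega$ on a closed subspace of finite codimension. On this subspace, apply nearly optimal functionals for $B$ to $\chi f$, and treat $E$ as above. Since $\|f\|_q\le\|\chi f\|_q+\|f\|_{L_q(E)}$, letting $\eta\to0$ gives the matching lower bound for $B$. ∎

**Boundary conditions can change the constant.** The last assertion of Theorem 3 fails for Kolmogorov and linear widths. Take real scalars, $n=r=p=1$, $q=2$ and $\Omega=(0,1)$. These two widths coincide here, and we denote them by $d_k$.

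Without boundary conditions, the closure of the class contains all constants and all step functions $\mathbf 1_{(x,1)}$. Modulo constants, the covariance operator of these steps, for uniformly distributed $x$, has eigenvalues $(\pi j)^{-2}$. Averaging the squared error over $x$ (Ismagilov's argument, see [Pi]) gives
$$d_k^2\ge\sum_{j\ge k}(\pi j)^{-2}\ge\frac1{\pi^2k}.$$

With $f(0)=f(1)=0$, the class lies in the closed convex hull of the functions $\pm\frac12\mathbf 1_{(x,y)}$. Their squared distance from the trigonometric polynomials of degree at most $J$ is
$$\frac1{2\pi^2}\sum_{j>J}\frac{\sin^2jz}{j^2},\qquad z=\pi(y-x).$$
Let $S=\sum_{j>J}j^{-2}\cos^2jz$. Keeping only even indices shows $4S\ge\sum_{j>J}j^{-2}\cos^22jz$. Since $\cos^2\xi+\cos^22\xi\ge7/16$ for all $\xi$, we get $S\ge\frac7{80}\sum_{j>J}j^{-2}$. Taking $k=2J+1$, the Dirichlet class therefore satisfies
$$\limsup_{k\to\infty}k\,d_k^2\le\frac{73}{80\,\pi^2}<\frac1{\pi^2}.$$

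## References

[AB1] T. Allard, H. Bölcskei, *Entropy of compact operators with applications to Landau–Pollak–Slepian theory and Sobolev spaces*, arXiv:2406.05556.

[AB2] T. Allard, H. Bölcskei, *Metric entropy of ellipsoids in Banach spaces: techniques and precise asymptotics*, arXiv:2504.18321.

[Be] T. Berger, *Rate Distortion Theory*, Prentice-Hall, 1971.

[BS] M. Sh. Birman, M. Z. Solomyak, *Piecewise-polynomial approximations of functions of the classes $W_p^\alpha$*, Mat. Sb. 73 (1967), 331–355.

[Do] D. L. Donoho, *Counting bits with Kolmogorov and Shannon*, technical report, Stanford University, 2000.

[EG] L. C. Evans, R. F. Gariepy, *Measure Theory and Fine Properties of Functions*, CRC Press, 1992.

[EH] W. D. Evans, D. J. Harris, *Fractals, trees and the Neumann Laplacian*, Math. Ann. 296 (1993), 493–527.

[EL] D. E. Edmunds, J. Lang, *Asymptotic formulae for s-numbers of a Sobolev embedding and a Volterra type operator*, arXiv:1504.02515.

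[ET] D. E. Edmunds, H. Triebel, *Function Spaces, Entropy Numbers, Differential Operators*, Cambridge University Press, 1996.

[KT] A. N. Kolmogorov, V. M. Tikhomirov, *ε-entropy and ε-capacity of sets in function spaces*, Uspekhi Mat. Nauk 14:2 (1959), 3–86.

[LMN] Y. Liokumovich, F. C. Marques, A. Neves, *Weyl law for the volume spectrum*, Ann. of Math. 187 (2018), 933–961.

[Lo] L. Lovász, *On the ratio of optimal integral and fractional covers*, Discrete Math. 13 (1975), 383–390.

[LP] H. Luschgy, G. Pagès, *Sharp asymptotics of the Kolmogorov entropy for Gaussian measures*, J. Funct. Anal. 212 (2004), 89–120.

[Ma] L. Mazurowski, *A Weyl law for the p-Laplacian*, arXiv preprint, 2019.

[Mi] T. Mieth, *Entropy and approximation numbers of weighted Sobolev spaces via bracketing*, arXiv:1509.00661.

[Pi] A. Pinkus, *n-Widths in Approximation Theory*, Springer, 1985.

[Tr] H. Triebel, *Entropy and approximation numbers of limiting embeddings; an approach via Hardy inequalities and quadratic forms*, J. Approx. Theory 164 (2012), 31–46.
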